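\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{dummy}{dummy}[section]
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{corollary}[dummy]{Corollary}
\newtheorem{proposition}[dummy]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\newtheorem{remark}[dummy]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\PM}{\mathrm{PM}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hX}{\widehat{X}}

\begin{document}

\title[Disjoint sections of elliptic Lefschetz fibrations.]{A note on disjoint sections of elliptic Lefschetz fibrations.}
\author{Claude}
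\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E(n) \to S^2$ be the elliptic Lefschetz fibration with $12n$ singular fibres. I will show that it has at most $45$ pairwise disjoint smooth sections, whatever the value of $n$. Equivalently, on a torus with at least $46$ punctures, no non-empty product of right-handed Dehn twists along non-separating curves is trivial. The proof uses an $SO(4,1)$ version of the Kapustin--Witten equations on an orbifold which is singular along the sections.
\end{abstract}

\maketitle

{\small \tableofcontents}

\section{Introduction.}

By the work of Kas and Moishezon (see \cite{GS}, Chapter 8), a relatively minimal genus one Lefschetz fibration over the sphere with at least one singular fibre is isomorphic to one of the elliptic fibrations $E(n) \to S^2$, $n \geq 1$. Configurations of smooth sections of these fibrations are much less understood. There are $k$ disjoint sections exactly when the monodromy factorization lifts to the pure mapping class group of the torus with $k$ marked points. Korkmaz and Ozbagci \cite{KO} wrote down such lifts for $k \leq 9$, and observed that $9$ is the maximum for $E(1)$. In general a section has self-intersection $-n$, so that $k \leq b^-(E(n)) = 10n-1$. This is the only upper bound for smooth sections that I know of, and it leaves open whether $k$ can be arbitrarily large.

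There are two reasons to expect a uniform bound. For holomorphic sections and $n \geq 2$, Miyaoka's logarithmic inequality \cite{M} gives $k(n-4) \leq 3(12n-2k)$, and hence $k \leq 35$. In the smooth category, Stipsicz and Szab\'o \cite{SS} conjecture that an embedded sphere $S$ in a $4$-manifold with $b^+>1$ and non-trivial Seiberg--Witten invariant satisfies $S^2 \geq -C\, b_2$ for a universal constant $C$, and they suggest $C=5$. Tubing $k$ disjoint sections together gives a sphere of square $-kn$, so this would imply $k \leq 59$. The classical inequalities of Rokhlin \cite{R} and Hsiang--Szczarba \cite{HS} are of the right shape, but they only apply to divisible homology classes.

My main result is that $k \leq 45$, for all $n$. This establishes unconditionally, and with a better constant, the consequence of the conjecture just described. As an application, on a cycle of at least $46$ projective lines no composition of spherical twists is a shift (Corollary \ref{twists}).

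The proof is gauge theoretic. I will regard the sections as an orbifold locus of order two, as in the work of Kronheimer and Mrowka \cite{KM1}. Rokhlin's inequality can be read as a bound on the index of $d^*+d^-$, twisted by a flat real line bundle with holonomy $-1$ around the surface. Such a line bundle need not exist, and I replace it by a bundle of rank four built from two $SO(3)$ instantons. For even $k$ the index becomes $4k+(k-46)n$. Elements of the kernel deform the instantons to solutions of equations of the kind introduced by Kapustin and Witten \cite{KW} (see also \cite{GU}), for the group $SO(4,1)$. In general such equations have no a priori bounds, as analyzed by Taubes \cite{T}. Here bounds come from Witten's deformation \cite{W} of the Hodge Laplacian, for a function without critical points of index one. The contradiction is obtained by counting the ends of a moduli space, in the tradition of Donaldson and of Fintushel and Stern \cite{FS1}. The idea of seeking Bogomolov--Miyaoka--Yau type inequalities in a coupled moduli space containing the instantons is familiar from the program of Feehan and Leness \cite{FL}, who use different equations.

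Section \ref{mapping} is topological: starting from $46$ disjoint sections, I construct a $4$-manifold, a surface in it, and a diffeomorphism, with a list of special properties. Section \ref{equations} introduces the equations and contains the analysis. In Section \ref{bound} I show that the properties on the list are incompatible, which proves the main result, Theorem \ref{main}.

\section{Positive relations on a punctured torus.}
\label{mapping}

Let $\bT_k$ be a torus $\bT$ with $k$ marked points, $\PM(\bT_k)$ its pure mapping class group, and $T_c$ the right-handed Dehn twist along a curve $c$. A \emph{positive relation} is an identity $T_{c_1}\cdots T_{c_N}=1$ in $\PM(\bT_k)$, with $N \geq 1$ and all $c_i$ non-separating. It determines a Lefschetz fibration $E(n) \to S^2$, where $N = 12n$, together with $k$ disjoint sections. Conversely, $k$ disjoint sections determine a positive relation (see \cite{KO}, \cite{GS}). Every section has square $-n$, because the boundary twist of a one-holed torus is $12$ times the generator in the abelianization of its mapping class group. The manifold $E(n)$ is simply connected, has $b^+=2n-1$ and $b^-=10n-1$, and is spin if $n$ is even.

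Let $\beta_1, \dots, \beta_k$ be parallel curves cutting $\bT$ into annuli with one marked point each, and let $\alpha$ be a curve meeting each $\beta_i$ once. I will identify homology and cohomology classes by Poincar\'e duality.

Let $\Sigma$ be a closed oriented surface in a closed oriented $4$-manifold $X$, and identify a neighborhood of $\Sigma$ with its normal disc bundle. Denote by $\hX$ the orbifold with underlying space $X$ whose charts along $\Sigma$ are
$$
(y,\zeta) \mapsto (y, \zeta^2/|\zeta|),
$$
where $y$ is a coordinate on $\Sigma$, the second entry is the normal coordinate, and the isotropy group acts by $\zeta \mapsto \pm\zeta$. These maps are Lipschitz, and on $X \setminus \Sigma$ any metric on $X$ is uniformly equivalent to any orbifold metric on $\hX$. Thus $X$ and $\hX$ have the same spaces of $L^p$ forms.

\begin{definition}
\label{adm}
A smooth function $f$ and a metric $h$ on $\hX$ form an \emph{admissible pair} if, at each critical point of $f$, either the Hessian is a positive multiple of $h$, or its trace on every $3$-plane is negative.
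\end{definition}

For $w \in H^2(X;\bZ)$ non-zero mod $2$, I write $D^w(1)$ for the Donaldson invariant of degree zero. It is the signed count of the instantons on the $SO(3)$ bundle with $w_2 = w$ whose moduli space has dimension zero.

\begin{proposition}
\label{model}
Assume that $\PM(\bT_{46})$ has a positive relation. Then, for some $n>0$ divisible by $4$, the manifold $X = E(n) \# 47\, \overline{\bC\bP}{}^2$ contains an oriented surface $\Sigma$ with the following properties.
\begin{itemize}
\item[(a)] $X \setminus \Sigma$ is simply connected, $\chi(\Sigma)=94$, and $\Sigma^2=-46n-2$.
\item[(b)] There is an admissible pair $(f,h)$ on $\hX$.
\item[(c)] There are $w_\pm \in H^2(X;\bZ)$ with $w_- - w_+=[\Sigma]$, $w_\pm^2 \equiv 0 \bmod 4$, and $D^{w_\pm}(1)$ odd. Modulo $2$, they are different from $0$ and from $w_2(X)$.
\item[(d)] There is an orientation preserving diffeomorphism $\varphi$ of both $X$ and $\hX$, which preserves $f$, is the identity near the critical points of $f$, and acts trivially on $H^2(X;\bZ/2)$. If $u \in H^2(X;\bZ)$ is congruent to $w_+$ or $w_-$ mod $2$, then $\varphi^*u \neq \pm u$.
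\end{itemize}
\end{proposition}

\begin{proof}
All non-separating twists are conjugate, so the hypothesis implies that the inverse of each of them is a product of such twists. There is therefore a positive relation $W=1$ which begins with $T_\alpha^3T_{\beta_1}\cdots T_{\beta_{46}}$. Let $\pi: E(n) \to \bC \cup \{\infty\}$ be the fibration defined by $W^4=1$, with sections $\sigma_1, \dots, \sigma_{46}$ and fibre class $F$. Note that $4$ divides $n$.

Place the first $49$ critical values in $\{|z|<1\}$, the remaining ones from the first copy of $W$ in $\{1<|z|<2\}$, and all the others in $\{3<|z|<\infty\}$. Over the annulus $N=\{2 \leq |z| \leq 3\}$ we can identify the fibration with $\bT \times N$, in such a way that the sections are constant. Choose tubular neighborhoods of the sections whose normal discs lie in fibres of $\pi$, and which are products over $N$.

\emph{The surface.} Let $Y$ be the complement of these neighborhoods in $\{|\pi| \leq 1\}$. It is a Lefschetz fibration over the disc, and its fibre is an annulus around $\alpha$ with $46$ bands attached. The curve $\beta_i$ runs once over the $i$-th band and over no other, so its $2$-handle cancels the corresponding $1$-handle of $Y$. What is left is a fibration by annuli with three singular fibres. Thus $Y$ is the plumbing of two spheres $S$, $S'$ of square $-2$, meeting once. Set
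$$
\Sigma = S \sqcup \sigma_1 \sqcup \dots \sqcup \sigma_{46},
$$
and let $X$ be the blow-up of $E(n)$ at $47$ interior points of $Y \setminus (S \cup S')$. The values of $\chi(\Sigma)$ and $\Sigma^2$ are as stated.

The exterior of $S$ in $Y$ is $\bR\bP^3 \times [0,1]$, with a $2$-handle attached along a circle fibre of $\bR\bP^3 \times \{1\}$. This fibre is the core of a Heegaard solid torus. The $2$-handle therefore cancels the $1$-handle of $\bR\bP^3 \times [0,1]$, and the exterior has a decomposition with one $0$-handle and no $1$-handles. Blowing up adds $2$-handles. The rest of the exterior of $\Sigma$ in $X$ consists of the remaining Lefschetz $2$-handles, and of $2$- and $3$-handles over a disc around $\infty$. This proves (a).

\emph{The function.} Let $\hX_0$ be the part of $\hX$ over the unit disc. It is obtained from the blown-up exterior of $S$ in $Y$ by attaching copies of $D^2 \times (D^2/\pm 1)$: a $2$-handle and a $4$-handle along $S$, and a $2$-handle along each section. On these handles the model functions $\pm|y|^2-|\zeta|^2$ are invariant. The usual construction then gives a Morse function $f$ on $\hX_0$, having the boundary as a regular top level, with one minimum and all other critical points of index at least $2$. Extend $f$ to $\hX$ as $c-|\pi|^{-2}$ for a suitable constant $c$, smoothing along $\partial \hX_0$ without creating critical points. The new critical points are the Lefschetz singularities, which have index $2$, and the points of the fibre over $\infty$.

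Along this fibre the Hessian is negative semi-definite of rank $2$, so the condition in Definition \ref{adm} holds for any metric. At the minimum, take $h$ equal to the Hessian. At the other critical points choose $h$ so that the negative eigenvalues are $-3$ and the positive ones are $1$. This proves (b).

\emph{The classes.} Consider the tori $\Lambda_\alpha = \alpha \times S^1$ and $\Lambda_\beta = \beta_1 \times S^1$ in $\bT \times N$. They are disjoint from $\Sigma$, and span an isotropic subspace. The curves $\alpha$ and $\beta_1$ bound on both sides of $\bT \times N$. Capping $\beta_1$ on the two sides gives a class $C$ with $C \cdot \Lambda_\alpha = \pm 1$ and $C \cdot \Lambda_\beta = 0$, and similarly with the roles reversed. In particular $\Lambda_\alpha$ and $\Lambda_\beta$ are linearly independent.

Modulo $2$, the intersection numbers with $(\Lambda_\alpha, F, \Sigma)$ are $(1,*,*)$ for $C$, $(0,1,0)$ for $\sigma_1$, $(0,0,1)$ for $S'$, and $(0,0,0)$ for $F$. Hence there is a class $w_+$ on $E(n)$ for which all three are odd. Its square is even, and after adding $F$ if necessary we have $w_+^2 \equiv 0 \bmod 4$. Then $w_- = w_+ + [\Sigma]$ has odd intersection with $\Lambda_\alpha$ and $F$, and $w_-^2 \equiv 0+2-2 \equiv 0 \bmod 4$. On $X$ both classes vanish on the exceptional spheres, so they differ from $w_2(X)$.

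The Donaldson series of $E(n)$ is $e^{Q/2}\sinh^{n-2}(F)$, where $Q$ is the intersection form \cite{FS3}. By the structure theorem \cite{KM2}, the series for a class $w$ is obtained by multiplying the coefficient of each $e^K$ by $(-1)^{(w^2+K\cdot w)/2}$. If $w \cdot F$ is odd, the result is $\pm e^{Q/2}\cosh^{n-2}(F)$. If also $w^2 \equiv 0 \bmod 4$, the moduli spaces have dimension divisible by $8$, so the constant term is $D^w(1)=\pm 1$. This number is unchanged by blowing up \cite{FS2}, which proves (c).

\emph{The diffeomorphism.} Let $\tau$ be a Dehn twist of $N$ preserving $|z|$, and let $\varphi$ be $\mathrm{id} \times \tau^2$ on $\bT \times N$, and the identity elsewhere. A class $u$ can be represented by a cycle meeting $\bT \times N$ in the product of a radial arc with a $1$-cycle $p\,\alpha+q\,\beta_1+m\,S^1$, and here $q = \pm u \cdot \Lambda_\alpha$. With suitable orientations,
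$$
\varphi_*u = u + 2(p\Lambda_\alpha+q\Lambda_\beta).
$$
Thus $\varphi$ acts trivially mod $2$. If $u \cdot \Lambda_\alpha$ is odd, then $\varphi_*u \neq u$. Also $\varphi_* u \neq -u$, since $\varphi_*u \cdot \Lambda_\alpha = u \cdot \Lambda_\alpha$. This proves (d).
\end{proof}

\section{The $SO(4,1)$ equations on $\hX$.}
\label{equations}

From now on I fix data as in Proposition \ref{model}. Choose a generic metric $g_0$ on $X$, and a generic path of metrics $g_s$, $s \in [0,1]$, with $g_1 = \varphi^*g_0$. Since $X$ is simply connected and $b^+>1$, the generic metric theorems (\cite{DK}, Section 4.3) allow us to assume the following.
\begin{itemize}
\item[(G1)] No non-zero integral class is represented by a closed $g_s$-anti-self-dual form, for any $s$.
\item[(G2)] On $SO(3)$ bundles with $w_2=w_\pm$ all instantons are irreducible. The moduli spaces for $g_0$, and the parametrized moduli spaces for the path, are regular.
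\end{itemize}
The dimension of these moduli spaces for a fixed metric is $-2p_1-6n$, and $p_1 \equiv w_\pm^2 \equiv 0 \bmod 4$. So $g_s$-instantons exist only if $p_1 \leq -3n$.

Set $h_s = (1-s)h+s\varphi^*h$. By (d), every pair $(f,h_s)$ is admissible. The equations will involve three metrics,
\begin{equation}
\label{metrics}
g_s, \qquad g_{s+\epsilon s(1-s)}, \qquad h_s,
\end{equation}
where $\epsilon \in [-1,1]$ is a parameter which is needed only for transversality. All constants below are independent of $s$ and $\epsilon$.

A \emph{pair} $P=(P_+,P_-)$ will consist of two $SO(3)$ bundles on $X$ with $w_2(P_\pm)=w_\pm$. Such bundles are classified by $p_1$, which can be any multiple of $4$ \cite{DW}. Define
$$
\kappa(P) = -\tfrac14\big(p_1(P_+)+p_1(P_-)\big) \in \bZ, \qquad \kappa_0 = \tfrac{3n}{2}.
$$
The obstruction to lifting $P$ along the double cover $SO(4) \to SO(3) \times SO(3)$ is $w_++w_- \equiv [\Sigma]$. Since $X \setminus \Sigma$ is simply connected, it carries a unique lift, which I regard as an oriented Euclidean bundle $V$ of rank $4$ with $\Lambda^\pm V$ associated to $P_\pm$. The map $H^2(X, X\setminus\Sigma;\bZ/2) \to H^2(X;\bZ/2)$ is injective, so the relative obstruction is the Thom class. This means that, in a trivialization of $P$ near any point of $\Sigma$, $V$ is the tensor product of $\bR^4$ with the real line bundle of monodromy $-1$. Using trivializations pulled back from $\Sigma$, we see that $V$ is an orbifold bundle on $\hX$, on which the isotropy acts as $-1$.

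A \emph{configuration} $(A,a)$ on $P$ consists of connections $A = (A_+,A_-)$ on $P_\pm$, of class $W^{1,6}$ on $X$, and of a $V$-valued $1$-form $a$, of class $W^{1,6}$ on $\hX$. Both are continuous. I also write $A$ for the induced connection on $V$. The gauge group $\cG$ consists of the automorphisms of $V$ which induce $W^{2,6}$ automorphisms of $P$. Thus $\cG = (\cG_+ \times \cG_-)/\pm 1$, where $\cG_\pm$ is the group of sections of $P_\pm \times_{Ad} SU(2)$. Set
$$
\Omega = F_A + a \wedge a^T, \qquad D_A a = \big(d_A^*a+2t\,\iota_{\nabla f}a,\ d_A^-a\big).
$$
Here $a \wedge a^T$ is the $\mathfrak{so}(V)$-valued $2$-form with entries $a_i \wedge a_j$, and the constant $t$ will be fixed in Lemma \ref{apriori}. The forms $\Omega$ and $d_Aa$ are the two components of the curvature of the $SO(4,1)$ connection $A+a$. The operator $D_A$ and all norms of $a$ are defined using $h_s$. The self-dual part $\Omega^+$ is defined using the first two metrics in (\ref{metrics}), one on each summand of $\mathfrak{so}(V) = \Lambda^+V \oplus \Lambda^-V$. Before perturbation, the equations are
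$$
\Omega^+=0, \qquad D_Aa=0.
$$
The first is posed on $X$ and the second on $\hX$. This causes no difficulty, since they are coupled only through terms of order zero, and both take values in $L^6$. Modulo gauge, the linearization is a compact perturbation of the sum of $D_A$ and the two instanton deformation operators.

\begin{lemma}
\label{index}
The index of $D_A$ is $2+4(\kappa_0-\kappa(P))$. The expected dimension of the space of solutions modulo gauge is $2-4(\kappa_0-\kappa(P))$.
\end{lemma}

\begin{proof}
We may take $A$ to be pulled back from $\Sigma$ near $\Sigma$, so that it is smooth on $\hX$. By Kawasaki's theorem \cite{Ka}, the index of $d^*+d^-$ with coefficients in an orbifold bundle is the sum of an integral over $\hX$ and an integral over $\Sigma$. For the trivial line bundle call them $I_0$ and $I_1$, so that $I_0+I_1=-(1+b^-)$. The integrals over $\hX$ of the Euler and signature forms are $\chi(X)-\frac12\chi(\Sigma)$ and $\mathrm{sign}(X)-\frac14\Sigma^2$ (see \cite{AL}, with cone angle $\pi$). Hence
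$$
I_0 = -(1+b^-)+\tfrac14\chi(\Sigma)-\tfrac18\Sigma^2.
$$
For $V$ the first integral is $4I_0+2p_1(V) = 4I_0-4\kappa(P)$. The second is $-4I_1$, because the isotropy acts as $-1$ and $c_1(V \otimes \bC)=0$ rationally. The index is therefore
$$
2\chi(\Sigma)-\Sigma^2-4(1+b^-)-4\kappa(P) = 188+(46n+2)-4(10n+47)-4\kappa(P),
$$
which is $2+4(\kappa_0-\kappa(P))$. The two instanton operators add $8\kappa(P)-12n = -8(\kappa_0-\kappa(P))$.
\end{proof}

In the next lemmas $\|\cdot\|$ is the $L^2$ norm, and $|\xi|^2 = -\tr \xi^2$ on $\mathfrak{so}(V)$.

\begin{lemma}
\label{identities}
Every configuration satisfies
\begin{equation}
\label{energy}
16\pi^2\kappa(P) = \|\Omega\|^2+2\|d_Aa\|^2-2\|\Omega^+\|^2-4\|d_A^-a\|^2,
\end{equation}
where $\Omega$ is measured with the metrics defining $\Omega^+$. Further, there is a constant $C_0$ such that, for any smooth function $\psi$ on $\hX$, the form $u = \psi a$ satisfies
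\begin{equation}
\label{bochner}
\|\nabla_Au\|^2 \leq \|d_Au\|^2+\|d_A^*u\|^2+C_0\|u\|^2+C_0\|\psi\,\Omega\|^2.
\end{equation}
\end{lemma}

\begin{proof}
In an orbifold chart $A$ is bounded and $dA$ is in $L^6$. By mollifying $A$ and $a$, we may integrate by parts as if they were smooth on $\hX$.

Put $B = a \wedge a^T$. We have $\tr(B \wedge B)=0$, $\tr(F_A \wedge B) = -a^T \wedge F_A \wedge a$, and
$$
d(a^T \wedge d_Aa) = (d_Aa)^T \wedge d_Aa - a^T \wedge F_A \wedge a.
$$
It follows that
$$
\int \tr(\Omega \wedge \Omega)+2\int (d_Aa)^T \wedge d_Aa = \int \tr(F_A \wedge F_A) = 16\pi^2\kappa(P).
$$
No metric appears in this formula. Splitting each form on the left into its self-dual and anti-self-dual parts, for its own metric, gives (\ref{energy}).

The Bochner formula for $h_s$ reads
$$
\|d_Au\|^2+\|d_A^*u\|^2 = \|\nabla_Au\|^2+\int \mathrm{Ric}(u,u)-\int\psi^2\langle F_A,B\rangle.
$$
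Since $-\langle F_A,B\rangle = |B|^2-\langle\Omega,B\rangle \geq -\frac14|\Omega|^2$, we get (\ref{bochner}).
\end{proof}

The following estimate is the reason for removing the $1$-handles in Section \ref{mapping}.

\begin{lemma}
\label{apriori}
One can choose $t$ and $R$ with the following property. If $\kappa(P) \leq \kappa_0$, and a configuration on $P$ satisfies $\|\Omega^+\|_{L^\infty}+\|D_Aa\|_{L^\infty} \leq 1$, then
$$
\|a\|+\|\nabla_Aa\|+\|a\|_{L^4}+\|F_A\| < R.
$$
\end{lemma}

\begin{proof}
Let $u = e^{-tf}a$, let $H$ be the Hessian of $f$, and set
$$
J = \|e^{-tf}d_Aa\|^2+\|e^{-tf}(d_A^*a+2t\,\iota_{\nabla f}a)\|^2.
$$
Then $J = \|d_Au+t\,df \wedge u\|^2+\|d_A^*u+t\,\iota_{\nabla f}u\|^2$. Integrating the cross terms by parts gives Witten's formula
$$
J = \|d_Au\|^2+\|d_A^*u\|^2+\int t^2|df|^2|u|^2+t\big(2H(u,u)-\tr H\,|u|^2\big).
$$
For any smooth function $\theta$, expanding $\|\nabla_Au+t\theta\,df \otimes u\|^2 \geq 0$ gives
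$$
\|\nabla_Au\|^2 \geq \int \big(t\theta \tr H+t\langle d\theta,df\rangle-t^2\theta^2|df|^2\big)|u|^2.
$$
Combining these two formulas with (\ref{bochner}), we find
$$
J+C_0\|e^{-tf}\Omega\|^2 \geq \int \big(t^2(1-\theta^2)|df|^2-C_0\big)|u|^2+t\,H_\theta(u,u),
$$
where $H_\theta = 2H+\big((\theta-1)\tr H+\langle d\theta,df\rangle\big)h_s$.

Choose $\theta$ with $|\theta| \leq \theta_0<1$, equal to $\theta_0$ near the critical points of the first kind in Definition \ref{adm}, and to $-\theta_0$ near those of the second kind. As $\theta_0 \to 1$, the form $H_\theta$ tends to $2H$ at the former points, and to $2(H-\tr H\cdot h_s)$ at the latter. Both are positive definite. Fix $\theta_0$ so that $H_\theta$ is positive definite on a neighborhood of the critical set. Outside this neighborhood the term in $t^2$ dominates. So we can fix $t$, independently of the configuration, such that the integrand is at least $|u|^2$ everywhere.

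By (\ref{energy}), $\|\Omega\|$ and $\|d_Aa\|$ are bounded. Hence $J$ is bounded, and so is $\|a\|$. Now (\ref{bochner}) with $\psi=1$ bounds $\|\nabla_Aa\|$. The Kato and Sobolev inequalities bound $\|a\|_{L^4}$, and finally $F_A = \Omega-a \wedge a^T$ is bounded in $L^2$.
\end{proof}

To achieve transversality I will use a variant of holonomy perturbations (compare \cite{Kr}). Fix a complete metric on $X \setminus \Sigma$. Let $\rho(x,y)$ be a smooth function with compact support in the set of pairs of points of $X \setminus \Sigma$ whose distance is less than the injectivity radius at $x$. For a section $v$ of $V$, set
$$
(K_\rho v)(x) = \int\rho(x,y)\,\Pi^A_{x,y}v(y)\,dy,
$$
where $\Pi^A_{x,y}$ is parallel transport along the shortest geodesic from $y$ to $x$. A \emph{test section} is an expression $K_{\rho_1}\cdots K_{\rho_m}(a(\xi))$, where $m \geq 1$ and $\xi$ is a compactly supported vector field on $X \setminus \Sigma$. It makes sense on every pair $P$. It is gauge equivariant, smooth in $A$, linear in $a$, and bounded pointwise by a multiple of $\|a\|$ which is independent of $A$.

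A \emph{perturbation} $\fp=(q,\ell)$ is given by two series. The terms of $q$ are of the form $\eta \otimes (v \wedge v')$, and those of $\ell$ of the form $\omega \otimes v$. Here $v,v'$ are test sections, and $\eta \in \Omega^2$, $\omega \in \Omega^0 \oplus \Omega^2$ have compact support in $X \setminus \Sigma$. The \emph{size} of $\fp$ is the least $\delta$ such that
$$
\|q(A,a)\|_{L^\infty} \leq \delta\|a\|^2, \qquad \|\ell(A,a)\|_{L^\infty} \leq \delta\|a\|
$$
for all configurations and all $s$, and the series are required to converge in size. The perturbed equations are
\begin{equation}
\label{eq}
\Omega^+ = q(A,a)^+, \qquad D_Aa = \ell(A,a)^-,
\end{equation}
where $\ell^-$ is the projection of $\ell$ to $(\Omega^0 \oplus \Omega^-)(V)$.

By a \emph{solution} I will always mean a solution of (\ref{eq}) with $\|a\| \leq R$, on a pair with $\kappa(P) \leq \kappa_0$. All perturbations will be so small that solutions satisfy the hypothesis of Lemma \ref{apriori}. In particular, no solution has $\|a\|=R$.

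\begin{proposition}
\label{compact}
Let $(A_i,a_i)$ be solutions for parameters $(s_i,\epsilon_i,\fp_i)$ which converge to $(s,\epsilon,\fp)$, the perturbations converging in size. After passing to a subsequence they live on a fixed pair $P$, and there are a finite set $Z \subset X$, a solution $(A,a)$ for $(s,\epsilon,\fp)$ on a pair $P'$, and isomorphisms $P \cong P'$ over $X \setminus Z$, such that
\begin{itemize}
\item $(A_i,a_i) \to (A,a)$ weakly in $W^{1,6}_{loc}$ away from $Z$, $a_i \to a$ in $L^2$, and every test section converges in $L^p$ for all $p<\infty$;
\item $\kappa(P') \leq \kappa(P)$, and if equality holds then $Z=\emptyset$ and the convergence is strong in $W^{1,6}$.
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma \ref{apriori} the measures $|F_{A_i}|^2+|a_i|^4$ have bounded mass. In particular only finitely many pairs occur. Pass to a subsequence for which the measures converge, and let $Z$ be the set of points at which the limit has an atom of mass at least $\epsilon_0$, for a small constant $\epsilon_0>0$.

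\emph{A local estimate.} Suppose that, on a small ball, $\xi=(A,a)$ is of class $W^{1,2}$ and has small $L^4$ norm, that $d^*A=0$, and that $\Omega^+$ and $D_Aa$ are bounded by $1$. I claim that $\xi$ is bounded in $W^{1,6}$ on a smaller ball. The assumptions give an equation
$$
\cD\xi = m\xi+e, \qquad |m| \leq C(|\xi|+1), \quad |e| \leq C.
$$
Here $\cD$ acts as $d^*+d^+$ on $A$, in a chart of $X$, and as $d^*+d^-$ on $a$, in a chart of $\hX$. If $\psi$ is a cut-off function, then $(\cD-m)(\psi\xi)$ is bounded in $L^4$. Freezing the coefficients of $\cD$ gives an isomorphism from the homogeneous Sobolev space $\dot W^{1,p}$ to $L^p$, for $p=2$ and $p=3$. Between these spaces, multiplication by $m$ has norm at most $C\|m\|_{L^4}$. So $\cD-m$ is a small perturbation of the frozen operator, and the same Neumann series inverts it for both values of $p$. Thus $\psi\xi$ is bounded in $W^{1,3} \subset L^{12}$. Then $m\xi$ is locally bounded in $L^6$, and the claim follows.

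\emph{Convergence away from $Z$.} By Uhlenbeck's gauge fixing theorem \cite{U1}, a $W^{1,2}$ connection on a ball with small $\|F_A\|$ has a gauge with $d^*A=0$ and $\|A\|_{L^4} \leq C\|F_A\|$. So the local estimate applies near each point outside $Z$. The usual patching argument (\cite{DK}, Section 4.4) gives a limit $(A,a)$ on $X \setminus Z$. The convergence is locally uniform, and the $L^4$ bound implies that $a_i \to a$ in $L^2$. For almost every $(x,y)$ the geodesic from $y$ to $x$ misses $Z$. By dominated convergence the test sections converge in $L^2$, and being uniformly bounded they converge in every $L^p$. Hence the right hand sides of (\ref{eq}) converge in every $L^p$, and the limit solves (\ref{eq}).

\emph{Extension over $Z$.} A $W^{1,2}_{loc}$ connection on a punctured $4$-ball, with curvature in $L^2$, is gauge equivalent near the puncture to a $W^{1,2}$ connection on the whole ball. No equation is needed for this (\cite{U2}; see also \cite{Ri}, Theorem V.6). Apply this to $A$, regarded locally as an $SU(2)\times SU(2)$ connection, and pass to a Coulomb gauge on a small ball. Since $a \in L^4$ and $\nabla_Aa \in L^2$, in the new gauge $a$ is also in $W^{1,2}$. By the local estimate $(A,a)$ is of class $W^{1,6}$. The gauge transformation relates two $W^{1,6}$ connections on the punctured ball, so it is in $W^{2,6}_{loc}$ there. We get a solution on bundles $P'_\pm$ over $X$. They have the same $w_2$ as $P_\pm$, since they agree with them away from $Z$.

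\emph{The charge.} Apply (\ref{energy}) on $P$ and on $P'$. The last two terms converge, and the first two are lower semi-continuous. Thus $\kappa(P') \leq \kappa(P)$. If equality holds, then $\Omega_i$ and $d_{A_i}a_i$ converge strongly in $L^2$. Let $\psi$ be a standard cut-off function on a ball of radius $\lambda$ around any point. From (\ref{bochner}), the second equation in (\ref{eq}), and the Kato and Sobolev inequalities, we get
$$
\limsup_i\|\psi a_i\|_{L^4} \leq C\big(\|\psi\,d_Aa\|+\|\psi\,\Omega\|+\|(\psi+|d\psi|)a\|+\|\psi\|\big).
$$
The right hand side tends to $0$ with $\lambda$, because $a$ is bounded. So $|a_i|^4$ does not concentrate at any point, and neither does $|F_{A_i}|^2 \leq C(|\Omega_i|^2+|a_i|^4)$. Hence $Z=\emptyset$. The convergence is now uniform, and the elliptic estimate, in Coulomb gauge relative to $A$, shows that it is strong in $W^{1,6}$.
\end{proof}

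\section{The bound on the number of sections.}
\label{bound}

Call a configuration \emph{full} if $a$ does not take values in a parallel sub-bundle of $V|_{X \setminus \Sigma}$ of rank less than $4$. A full configuration has trivial stabilizer in $\cG$. Its test sections span $V_x$ at every $x \in X \setminus \Sigma$. Indeed, $V_x$ is spanned by the parallel transports of the values of $a$ along broken geodesics, and these are limits of values of test sections with concentrated kernels. Conversely, if four test sections are independent at some point, the configuration is full.

\begin{lemma}
\label{full}
If $|\epsilon|$ and the size of $\fp$ are small enough, then for every $s$ all solutions with $a \neq 0$ are full. For solutions with $a=0$, $V$ has no parallel sub-bundle of rank $1$, $2$ or $3$.
\end{lemma}

\begin{proof}
Assume first that $\epsilon=0$ and $\fp=0$. If either claim fails, there is a parallel splitting $V = V_1 \oplus V_2$ into non-zero summands, such that $a$ takes values in $V_1$. Both summands are orientable, as $X \setminus \Sigma$ is simply connected. The holonomy around a small meridian tends to $-1$, so both have rank $2$.

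The sum and the difference of their volume forms are parallel sections of $\Lambda^\pm V$. They are locally Lipschitz, so they extend across $\Sigma$ and reduce $P_\pm$ to circle bundles. Let $e_\pm$ be the Euler classes, which are congruent to $w_\pm$ mod $2$. If $F_j$ is the curvature of $V_j$, then with suitable orientations these circle bundles have curvature $F_1 \pm F_2$. So $e_+-e_-$ is represented by a multiple of $F_2$. Now $a \wedge a^T$ takes values in $\Lambda^2V_1$, and therefore $\Omega^+=0$ implies that $F_2$ is $g_s$-anti-self-dual. On the other hand $e_+-e_- \equiv [\Sigma]$ is non-zero mod $2$, since $\Sigma^2 \equiv 2 \bmod 4$. This contradicts (G1).

If the lemma were false, there would be counterexamples with $\epsilon_i \to 0$ and $\fp_i \to 0$. Let $(A,a)$ be a limit as in Proposition \ref{compact}. If $a \neq 0$ it is full, and the convergence of test sections shows that $(A_i,a_i)$ is full for large $i$. If $a=0$, then $A_\pm$ are instantons, so $\kappa(P') \geq \kappa_0$ and the convergence is strong. Parallel sub-bundles for $A_i$ would then subconverge to one for $A$. In both cases we have a contradiction.
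\end{proof}

Now let $P$ be the pair with $p_1(P_\pm)=-3n$, so that $\kappa(P)=\kappa_0$. As in \cite{KM3}, I blow up the locus $a=0$ by writing $a=rb$, with $\|b\|=1$ and $0 \leq r \leq R$. The equations become
\begin{equation}
\label{blown}
F_A^+ = r^2\big(q(A,b)-b \wedge b^T\big)^+, \qquad D_Ab = \ell(A,b)^-.
\end{equation}
Given $\epsilon$ and a path of small perturbations $\fp_s$, let $M_s$ be the space of solutions $(A,r,b)$ of (\ref{blown}) modulo $\cG$, and let $\cM = \bigcup_s \{s\} \times M_s$. By Lemma \ref{full}, $(A,b)$ is always full, so $\cG$ acts freely. Let $\cN$ be the space of triples $(s,[A_+],[A_-])$, where $A_\pm$ are instantons on $P_\pm$ for the first two metrics in (\ref{metrics}). The locus $\{r=0\} \subset \cM$ maps to $\cN$.

\begin{proposition}
\label{moduli}
One can choose $\epsilon$ and $\fp_s$, with $\fp_1=\varphi^*\fp_0$, so that:
\begin{itemize}
\item $\cN$ is a compact $1$-manifold, with an odd number of points over $s=0$;
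\item $M_0$ is a compact surface, and its boundary $\{r=0\}$ consists of one circle $\bR\bP^1$ over each of these points;
\item $\cM$ is a compact $3$-manifold with corners, with faces $M_0$, $M_1$ and $\{r=0\}$.
\end{itemize}
Further, $\cM$, $M_0$ and $M_1$ have compatible orientations, which are canonical up to one overall sign.
\end{proposition}

\begin{proof}
\emph{Transversality.} By (G2) and Uhlenbeck compactness, the parametrized instanton moduli spaces of $P_\pm$ are compact $1$-manifolds. The space $\cN$ is their fibre product with respect to the map $s \mapsto s+\epsilon s(1-s)$. By Sard's theorem it is transverse for almost all small $\epsilon$, and I fix such a value. The number of points over $s=0$ is odd by Proposition \ref{model} (c).

Choose countable dense sets of the data $\rho,\xi,\eta,\omega$, and list the resulting terms as $\fp^1,\fp^2,\dots$. Consider the Banach space of series $\sum c_j\fp^j$ with $\sum C_j|c_j|<\infty$. Here the $C_j$ grow so fast that the series converge in size, and with all their derivatives on bounded sets of configurations, on each of the countably many pairs. At a full configuration the test sections span $V$ at every point of $X \setminus \Sigma$. Hence the values of the terms of $q$, and of those of $\ell$, span dense subspaces of the targets of the two equations. As the linearization is Fredholm modulo gauge, the universal equations are transverse at all solutions with $a \neq 0$. The restriction of (\ref{blown}) to $r=0$ is transverse too: the first equation cuts out $\cN$ regularly, and the terms of $\ell$ take care of the second.

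By the Sard--Smale theorem there is an arbitrarily small $\fp_0$ for which all these spaces are regular at $s=0$. By naturality $\varphi^*\fp_0$ has the same property at $s=1$. Then, for a small generic $\fp'$, the path
$$
\fp_s = (1-s)\fp_0+s\,\varphi^*\fp_0+s(1-s)\fp'
$$
makes the parametrized spaces regular. By Lemma \ref{index}, $M_0$ has dimension $2$ and $\cM$ has dimension $3$. The stabilizer of a pair of instantons is $\{\pm 1\}$, so the part of $\partial M_0$ above it is the projectivized kernel of $D_A-\ell(A,\cdot)^-$. This kernel is non-zero because the index is $2$, and it has dimension exactly $2$ by regularity.

\emph{Compactness.} On a pair $P'$ with $\kappa(P')<\kappa_0$ there are no solutions, for any $s$. Those with $a=0$ are excluded by (G2). Those with $a \neq 0$ form a regular parametrized space, of dimension $3-4(\kappa_0-\kappa(P'))<0$. By Proposition \ref{compact}, for any sequence in $\cM$ the configurations $(A_i,r_ib_i)$ subconverge strongly. The $b_i$ have norm $1$ and solve linear elliptic equations with converging coefficients, so they subconverge as well. Recall also that $r=R$ does not occur.

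\emph{Orientations.} The elements of $\cG_\pm$ are sections of the sphere bundle of $\bR \oplus \mathrm{ad}\,P_\pm$. By the Pontryagin--Thom construction, their homotopy classes correspond to bordism classes of $1$-manifolds in $X$ whose normal bundle is identified with $\mathrm{ad}\,P_\pm$. As $X$ is simply connected there are at most two classes, and they coincide when $w_2(P_\pm) \neq w_2(X)$ (compare \cite{AMR}). So $\cG$ is connected, by Proposition \ref{model} (c). The determinant line of the linearized equations is a $\cG$-equivariant line bundle on the contractible space of all $(s,A,a)$. It has therefore exactly two orientations, both $\cG$-invariant, and either of them orients the moduli spaces.
\end{proof}

Everything is now in place for the main theorem.

\begin{theorem}
\label{main}
For every $n \geq 1$, the Lefschetz fibration $E(n) \to S^2$ has at most $45$ pairwise disjoint smooth sections. Equivalently, if $k \geq 46$, no non-empty product of right-handed Dehn twists along non-separating curves is trivial in $\PM(\bT_k)$.
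\end{theorem}

\begin{proof}
Suppose not. Forgetting marked points, we get a positive relation in $\PM(\bT_{46})$, so all the constructions above apply. I will use the moduli space to produce a class which contradicts Proposition \ref{model} (d).

Since $\cG$ acts freely, there are universal $SO(3)$ bundles $\bP_\pm$ on $\cM \times X$. Over $\{r=0\}$ they are pulled back from the universal bundles on $\cN \times X$. They therefore extend to $\widehat\cM \times X$, where $\widehat\cM$ is the union of $\cM$ and the mapping cylinder of $\{r=0\} \to \cN$. This space contains the closed oriented surfaces $\widehat M_0$ and $\widehat M_1$, obtained from $M_0$ and $M_1$ by capping each boundary circle with a disc. Consider the slant products
$$
u_\pm = p_1(\bP_\pm)/[\widehat M_0] \in H^2(X;\bZ).
$$

\emph{Invariance.} The cycle $\widehat M_1-\widehat M_0$ is homologous, through $\cM$, to a cycle in the mapping cylinder. The cylinder retracts onto the $1$-manifold $\cN$, so $[\widehat M_0]=[\widehat M_1]$. On the other hand $\varphi^*P \cong P$, because $\varphi$ preserves $w_2(P_\pm)$ and $p_1(P_\pm)$. This isomorphism lifts to $V$, since $X \setminus \Sigma$ is simply connected. The equations at $s=1$ are the pull-back of those at $s=0$. Thus $\varphi$ identifies $\widehat M_0$ with $\widehat M_1$, compatibly with the universal bundles, and with the orientations up to one overall sign. It follows that each of the classes $u_+$ and $u_-$ is preserved by $\varphi^*$ up to sign.

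\emph{Parity.} Fix $x \in X \setminus \Sigma$, and let $\nu_\pm \in \bZ/2$ be the value of $w_2(\bP_\pm)$ on $\widehat M_0 \times \{x\}$. Over $M_0 \times \{x\}$, the action of $\cG$ on $V_x$ gives a lift of $(\bP_+,\bP_-)$ to $SO(4)$. A boundary circle of $M_0$ is traversed by keeping $A$ fixed and moving from $b$ to $-b$, and it is closed up by $-1 \in \cG$. So, relative to the trivialization of $(\bP_+,\bP_-)$ over the capping disc, the lift has monodromy $-1$. Each disc therefore contributes $1$ to the obstruction to lifting over $\widehat M_0$. This obstruction is $\nu_++\nu_-$, and the number of discs is odd. Hence
$$
\nu_++\nu_-=1.
$$

\emph{Conclusion.} Say that $\nu_+=1$, the other case being identical. As $X$ is simply connected, $w_2(\bP_+)$ on $\widehat M_0 \times X$ is the reduction of an integral class $w_++\mu$, where $\mu \in H^2(\widehat M_0;\bZ)$ has odd total degree. For an $SO(3)$ bundle, $p_1$ is congruent mod $4$ to the square of any integral lift of $w_2$. Taking the slant product of $(w_++\mu)^2$ with $[\widehat M_0]$, we get
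$$
u_+ \equiv 2w_+ \mod 4.
$$
So $\frac12u_+$ is an integral class, congruent to $w_+$ mod $2$, which is preserved by $\varphi^*$ up to sign. This contradicts Proposition \ref{model} (d).
\end{proof}

Theorem \ref{main} has a counterpart under mirror symmetry. Let $C_k$ be a cycle of $k$ projective lines over an algebraically closed field. Sibilla \cite{Si} showed that a central extension of $\PM(\bT_k)$ acts on $D^b(Coh(C_k))$, with $T_\alpha$ acting as the spherical twist $T_{\mathcal O}$, and the $T_{\beta_i}$ as twists along skyscraper sheaves. For small $k$ there are compositions of spherical twists which are shifts. For instance, if $k=2$, the word $(T_{\beta_1}T_\alpha T_{\beta_2})^4$ acts as $[2]$.

\begin{corollary}
\label{twists}
If $k \geq 46$, no non-empty composition of twists along spherical objects of $D^b(Coh(C_k))$ is isomorphic to a shift.
\end{corollary}

\begin{proof}
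Opper \cite{O} constructs a homomorphism from the auto-equivalence group to the mapping class group of $\bT_k$, which kills the shift and sends $T_{\mathcal O}$ to a Dehn twist along a non-separating curve. He also proves that auto-equivalences act transitively on spherical objects, so every spherical twist is conjugate to $T_{\mathcal O}$. The images of the spherical twists are thus non-separating Dehn twists, all of the same handedness, and Theorem \ref{main} applies.
\end{proof}

\begin{remark}
I do not claim that $45$ is optimal. It cannot be lowered below $25$. Indeed, the elliptic modular surface of level five \cite{Sh} fibres over the sphere with twelve fibres of type $I_5$, and has $25$ disjoint torsion sections. The monodromy around each singular fibre is a product of five non-separating twists, which gives a positive relation of length $60$ in $\PM(\bT_{25})$.
\end{remark}

\end{document}
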